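\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up of one directional derivative]{Blow-up of the critical norm of one directional derivative at a Navier-Stokes singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a finite energy solution $v$ of the 3D Navier-Stokes equations first loses smoothness at time $T^*$, then for every direction $e$ the scale-invariant norm $\|e\cdot\nabla v\|_{L^{3/2}}$ is unbounded as $t\uparrow T^*$. The same holds for any two components of the vorticity. This settles the endpoint case of the regularity criteria of Chae-Choe and Kukavica-Ziane, with no smallness condition and no assumption on the remaining derivatives.

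Our strategy resembles one of Barker \cite{Ba}, in which an approximate symmetry yields a region of regularity and Carleman inequalities then yield a lower bound on the blow-up profile. Here the symmetry is translation in the direction $e$. The strategy requires scale-invariant control of the whole velocity field, and our main new result is that a critical bound on $e\cdot\nabla v$ provides it. This is proved by an energy estimate in slabs that shrink at a speed set by the dissipation, together with the conservation of vorticity for the 2D Euler equations.
\end{abstract}

\maketitle

\section{Introduction}
A basic question for the 3D Navier-Stokes equations
\begin{equation}\label{eq:NSE}
\partial_t v-\Delta v+v\cdot\nabla v+\nabla p=0,\qquad \dv v=0,\qquad v(\cdot,0)=v_0
\end{equation}
is which quantities must become large when a singularity forms. Such necessary conditions restrict the shape of a singular solution. They have gained in interest now that blow-up has been constructed in the presence of smooth forcing (see \cite{LR} for an account).

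The first conditions of this kind are due to Leray \cite{Le}. In terms of derivatives, Beir\~ao da Veiga \cite{BdV} showed that a solution stays smooth as long as $\nabla v$ belongs to
\begin{equation}\label{eq:scale}
L^q(0,T;L^r(\R^3))\qquad\text{with}\quad \frac2q+\frac3r=2,\quad \frac32<r<\infty.
\end{equation}
The endpoint $(q,r)=(\infty,\frac32)$ is of a different nature, because the norm does not become small on short time intervals. For the full gradient it follows from the theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} on solutions bounded in $L^3$. That theorem was extended to Besov spaces in \cite{GKP} and made quantitative by Tao \cite{Ta}.

Since flows that do not depend on $x_3$ are smooth, one expects that it is enough to control the failure of a flow to be two-dimensional. Chae and Choe \cite{CC} proved that \eqref{eq:scale} is needed only for two components of the vorticity $\omega=\nabla\times v$. Kukavica and Ziane \cite{KZ} proved, for a range of $r$, that it is needed only for $\partial_3v$. To our knowledge the endpoint has remained open for both criteria, unless the norm is small. The difficulty is that these norms do not see two-dimensional flows at all. They therefore give no evident scale-invariant bound on $v$, and the method of \cite{ESS} starts from such a bound.

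In this paper we
\begin{itemize}
\item prove both criteria at the endpoint,
\item show that a critical bound on $\partial_3v$ alone forces a Type I bound on $v$, and
\item obtain a lower bound for $\partial_3v$ at the blow-up time, at every small scale.
\end{itemize}

\subsection{Main results}
The terms `strong solution', `weak Leray-Hopf solution' and `singular point', and the scaled energy $\mathbf I(z,r)$, are defined in Section \ref{sec:notation}. We write $x=(x',x_3)$.

\begin{theorem}\label{thm:main}
Let $v$ be a strong solution of \eqref{eq:NSE} with first blow-up time $T^*<\infty$. Then for every unit vector $e\in\R^3$
\begin{equation}\label{eq:main}
\limsup_{t\uparrow T^*}\|e\cdot\nabla v(\cdot,t)\|_{L^{3/2}(\R^3)}=\limsup_{t\uparrow T^*}\|e\times\omega(\cdot,t)\|_{L^{3/2}(\R^3)}=\infty.
\end{equation}
Consequently, a weak Leray-Hopf solution for which $\partial_3v$ or $(\omega_1,\omega_2)$ belongs to $L^\infty(0,T;L^{3/2}(\R^3))$ is smooth on $\R^3\times(0,T]$.
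\end{theorem}

Theorem \ref{thm:main} is deduced from the next two results, which hold under weaker assumptions.

\begin{theorem}\label{thm:typeI}
Let $v$ be a strong solution on $\R^3\times[0,T^*)$ with $T^*<\infty$. Suppose that for some $A<\infty$
\begin{equation}\label{eq:H}
\|v(\cdot,a,t)-v(\cdot,b,t)\|_{L^{3/2}(\R^2)}\le A|a-b|^{\frac13}\qquad\forall a,b\in\R,\ t\in(0,T^*).
\end{equation}
Then $v\in L^\infty(\frac{T^*}{2},T^*;\dot B^{-1}_{\infty,\infty}(\R^3))$. Moreover, there exist $M$ and $r_0>0$ such that
\begin{equation}\label{eq:typeI}
\mathbf I(z,r)\le M\qquad\forall z\in\R^3\times[\tfrac{T^*}{2},T^*],\ 0<r\le r_0.
\end{equation}
\end{theorem}

For the last theorem we use the norm
\begin{equation}\label{eq:X}
\|f\|_X:=\sup_{E\subset\R,\ 0<|E|<\infty}|E|^{-\frac13}\int_E\|f(\cdot,x_3)\|_{L^{3/2}(\R^2)}\,dx_3.
\end{equation}
We have $\|f\|_X\le\|f\|_{L^{3/2}(\R^3)}$, and $X$ also contains $|x|^{-2}$. The bound $\|\partial_3v\|_X\le A$ is scale-invariant and implies \eqref{eq:H}.

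\begin{theorem}\label{thm:profile}
Let $v$ be a strong solution on $\R^3\times[0,T^*)$ with a singular point at $(x_0,T^*)$. Suppose that $\sup_{0<t<T^*}\|\partial_3v(\cdot,t)\|_X<\infty$. Then there exist $\eps,r_1>0$ and $\Lambda>1$ such that
\begin{equation}\label{eq:profile}
\int_{r<|x-x_0|<\Lambda r}|\partial_3v(x,T^*)|\,dx\ge\eps r\qquad\forall r\in(0,r_1).
\end{equation}
\end{theorem}

\subsection{Comparison with previous literature and strategy}
\subsubsection{Criteria involving one direction}
Regularity in terms of $\partial_3v$ was studied by Penel and Pokorn\'y \cite{PP}. In the scale-invariant class \eqref{eq:scale} it was proved for $\frac94\le r\le3$ in \cite{KZ}. The range was extended in several steps, to $\frac32<r\le3$ by Skal\'ak \cite{Sk} and to $\frac32<r\le6$ by Chen, Fang and Zhang \cite{CFZ}. Chen, Le and Qian \cite{CLQ} treated all finite $r>\frac32$ with a Lorentz space in time. We refer to \cite{Mi} for a survey and to \cite{GXZ,LYZ} for recent critical criteria on one velocity component. All of these criteria have a finite time exponent.

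For norms that are only bounded in time, the criterion of \cite{CC} holds when $(\omega_1,\omega_2)$ is small in $L^\infty_tL^{3/2}_x$. Wang and Zhang \cite{WZ} allow $v_3$ to be large in a critical Besov space, but they assume a bound for $(v_1,v_2)$ in $L^\infty_tBMO^{-1}$ and a vanishing condition at the final time. Theorem \ref{thm:main} requires neither smallness nor any further bound.

\subsubsection{Obtaining a lower bound on the blow-up profile}
In \cite{Ba}, Barker bounds the blow-up profile from below in annuli when the initial data is approximately axisymmetric. Building on an observation of Palasek \cite{Pa}, he uses that a concentration far from the axis must repeat itself along a circle, which the data cannot afford. This gives an exterior region of regularity. In that region Carleman inequalities carry vorticity concentration forward to the blow-up time, as in \cite{Ta,BP}.

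Our argument is similar, with vertical lines in place of circles. At large distances, a rescaled solution with $\partial_3v$ bounded in $X$ is almost independent of $x_3$. A singular point there would have to repeat itself along a line, which partial regularity forbids. Backward uniqueness in the resulting exterior region gives \eqref{eq:profile}, and summing over disjoint annuli as in \cite{Ta,Ba} gives Theorem \ref{thm:main}. We need the Carleman inequalities only through their qualitative consequences in \cite{ESS}.

\subsubsection{Obtaining the Type I bound}
In \cite{Ba} the scale-invariant energy estimates come from the $L^3$ norm of the data. Nothing of this kind is available here, and most of the paper is devoted to Theorem \ref{thm:typeI}.

We localize the energy with a weight that depends only on $x_3$ and $t$, as Chae and Wolf \cite{CW} do (see also \cite{CLQ}). Such a weight does not see the energy flux of a two-dimensional flow. In those works the width of the weight is parabolic. Our width $L(t)$ shrinks at the speed $L^{-1}+U$, where $U^2$ is the weighted dissipation. With this choice, the error made while $L$ is halved is controlled by the size $G$ of the vertical average of $v$ (Proposition \ref{pro:energy}).

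The constant in front of $G$ is large, so we must show that $G$ is small compared with the dissipation. If it is not, a rescaling produces a nonzero ancient solution of the 2D Euler equations whose mean enstrophy tends to zero in the distant past. The theory of DiPerna and Lions \cite{DL} rules this out (Proposition \ref{pro:euler}). Euler limits have been used to study Type II scenarios by Seregin \cite{Se2} and by Constantin, Ignatova and Vicol \cite{CIV}.

These estimates bound the dissipation on average over scales. To obtain a bound at every scale, we prove an inductive step that reproduces its own hypothesis after a fixed ratio of scales (Proposition \ref{pro:inductive}). As in the recursion of \cite{Ba}, the point is that this ratio does not degenerate along the iteration.

\subsection{Remarks}
\subsubsection{The strain}
Let $S$ be the symmetric part of $\nabla v$. Then $2Se_3=\partial_3v+\nabla v_3$ and $\dv(2Se_3)=\Delta v_3$. Hence $\|\partial_3v\|_{L^{3/2}}\lesssim\|Se_3\|_{L^{3/2}}$, and \eqref{eq:main} also holds for $Se$.

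\subsubsection{What is not proved}
The argument uses compactness and gives no rate in \eqref{eq:main}. We do not know whether the upper limits are limits. We also do not treat the endpoint criterion $v_3\in L^\infty_tL^3_x$ for one velocity component.

\subsection{Notation}\label{sec:notation}
\subsubsection{Constants, vectors and domains}
We write $a\lesssim b$ if $a\le Cb$; the dependence of $C$ is specified in Section \ref{sec:slab}. The operators $\nabla'$, $\Delta'$ and $\dv'$ act in $x'\in\R^2$, and $V'=(V_1,V_2)$ for a vector field $V$. We sum over repeated indices and put $\langle a\rangle=(1+a^2)^{1/2}$. For $z=(x,t)$ we set $Q(z,r)=B(x,r)\times(t-r^2,t)$ and $Q(r)=Q(0,r)$.

\subsubsection{Function spaces and norms}
For a function of $x'$ alone, $\|\cdot\|_r$ is the norm of $L^r(\R^2)$. We use $\|f\|_{\dot B^{-1}_{\infty,\infty}}=\sup_{\rho>0}\rho\|e^{\rho^2\Delta}f\|_{L^\infty(\R^3)}$ and
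\[
\mathbf I(z,r):=\sup_{t-r^2<t'\le t}\frac1r\int_{B(x,r)}|v(\cdot,t')|^2+\frac1r\int_{Q(z,r)}|\nabla v|^2+\frac1{r^2}\int_{Q(z,r)}\big(|v|^3+|p|^{\frac32}\big).
\]

\subsubsection{Notions of solutions and singularity}
A \emph{strong solution} on $[0,T^*)$ belongs to $C([0,T^*);H^1(\R^3))\cap L^2_{loc}([0,T^*);H^2(\R^3))$. It is smooth for $t>0$, and its pressure is $p=\cR_{ij}(v_iv_j)$ with $\cR_{ij}=(-\Delta)^{-1}\partial_i\partial_j$. We write $v(\cdot,T^*)$ for its weak limit in $L^2$ as $t\uparrow T^*$. If it cannot be continued as a strong solution, $T^*$ is the \emph{first blow-up time}.

A \emph{weak Leray-Hopf solution} is a distributional solution in $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$, weakly continuous in time, that satisfies the energy inequality starting from almost every time. \emph{Suitable weak solutions} are as in \cite[Definition 2.1]{AB}. A point $z$ is \emph{singular} if $v$ is unbounded in every $Q(z,r)$.

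\section{Energy estimates in shrinking slabs}\label{sec:slab}
In Sections \ref{sec:slab}--\ref{sec:induction}, $v$ is as in Theorem \ref{thm:typeI}. After moving the origin of time slightly forward, we may assume that $v\in C^\infty([0,T^*);H^k(\R^3))$ for every $k$. Fix a \emph{centre} $(a,t_0)\in\R\times[\frac{T^*}{2},T^*)$. All constants may depend on $A$, $T^*$ and the restriction of $v$ to $[0,\frac{T^*}{2}]$. They never depend on the centre. By translation we take $a=0$.

For $L>0$ let
\[
\Phi_L(x_3):=\frac1\pi\frac{L}{L^2+x_3^2},\qquad U(L,t):=\Big(\int_{\R^3}\Phi_L|\nabla v(x,t)|^2dx\Big)^{\frac12}.
\]
The function $U$ is continuous and bounded for $t\le t_0$. By Peano's theorem there is therefore a solution $L(t)$ on $[0,t_0]$ of
\begin{equation}\label{eq:ODE}
\frac{d}{dt}L^2=-2\big(1+L\,U(L,t)\big),\qquad L(t_0)=0.
\end{equation}
When $L\ge1$ we have $|\dot L|\le1+\|\nabla v\|_{L^2(\R^3)}$. So \eqref{eq:ODE} and the energy identity give
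\begin{equation}\label{eq:L0}
(T^*)^{\frac12}\le L(0)\lesssim1.
\end{equation}
From now on $\Phi=\Phi_{L(t)}$ and $U=U(L(t),t)$. We use $s:=-\log L(t)\in[s_0,\infty)$ as a new time variable, and define
\begin{gather*}
\bar v:=\int_\R\Phi v\,dx_3,\qquad w:=v-\bar v,\qquad \bar p:=\sum_{i,j\le2}(-\Delta')^{-1}\partial_i\partial_j(\bar v_i\bar v_j),\\
y:=1+LU,\qquad G:=L^{\frac13}\|\bar v\|_3,\qquad H:=\frac12\int_{\R^3}\Phi|v|^2dx.
\end{gather*}
Then $\dot L=-y/L$, and
\begin{equation}\label{eq:ds}
ds=yL^{-2}dt,\qquad (y-2)\,ds\le U^2dt\le y\,ds.
\end{equation}
Also $y(s_0)+G(s_0)\lesssim1$. The quantities $y$, $G$, $H$ and the assumption \eqref{eq:H} are invariant under the Navier-Stokes scaling. To prove a scale-invariant estimate at a given instant, we may thus assume that $L=1$.

We first estimate the fluctuation $w$. Put $\cS_R:=\{|x_3|<R\}$ and
\[
\Sigma:=v\otimes v-\bar v\otimes\bar v=w\otimes w+w\otimes\bar v+\bar v\otimes w.
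\]

\begin{lemma}[Bounds for the fluctuation]\label{lem:w}
Suppose that $L=1$. Then for $R\ge1$
\begin{gather}
\|\nabla'\bar v\|_2\le U,\qquad\|\bar v\|_6^2\lesssim yG,\qquad\|w(\cdot,x_3)\|_{3/2}\lesssim\langle x_3\rangle^{\frac13},\label{eq:w1}\\
\|w\|_{L^{3/2}(\cS_R)}\lesssim R,\qquad\|w\|_{L^3(\cS_R)}\lesssim R^{\frac34}y^{\frac12},\qquad\|w\otimes\bar v\|_{L^{6/5}(\cS_R)}\lesssim R^{\frac76}(yG)^{\frac12},\label{eq:w2}\\
\|\Sigma\|_{L^1(\cS_R)}\lesssim R^{\frac74}(y^{\frac12}+G),\qquad\|\Sigma\|_{L^{3/2}(\cS_R)}\lesssim R^{\frac32}(y+y^{\frac12}G).\label{eq:w3}
\end{gather}
\end{lemma}
\begin{proof}
We use the planar Gagliardo-Nirenberg inequalities
\[
\|f\|_6^2\lesssim\|f\|_3\|\nabla'f\|_2,\qquad\|f\|_3^2\lesssim\|f\|_{3/2}\|\nabla'f\|_2.
\]
As $\int\Phi\,dx_3=1$, Jensen's inequality gives $\|\nabla'\bar v\|_2\le U$, and the bound for $\|\bar v\|_6$ follows. By \eqref{eq:H},
\[
\|w(\cdot,x_3)\|_{3/2}\le A\int_\R\Phi(b)|x_3-b|^{\frac13}db\lesssim\langle x_3\rangle^{\frac13}.
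\]
This proves \eqref{eq:w1} and the first bound in \eqref{eq:w2}. Since $\Phi\gtrsim R^{-2}$ on $\cS_R$, we have $\|\nabla'w\|_{L^2(\cS_R)}\lesssim RU$. Therefore
\[
\|w\|_{L^3(\cS_R)}^3\lesssim R^{\frac12}\int_{-R}^R\|\nabla'w(\cdot,x_3)\|_2^{\frac32}dx_3\lesssim R^{\frac34}(RU)^{\frac32}.
\]
The other bounds follow from H\"older's inequality and $\|\bar v\|_{L^r(\cS_R)}=(2R)^{1/r}\|\bar v\|_r$.
\end{proof}

Next we compare the pressure with its two-dimensional counterpart. Sums over $R$ always run over $R=1,2,4,\dots$.

\begin{lemma}[Bounds for the pressure]\label{lem:p}
Suppose that $L=1$ and let $q:=p-\bar p$. Then for $\xi\in H^2(\R^2)$ and $k=1,2,3$
\begin{equation}\label{eq:p1}
\Big|\int_{\R^3}q\,\partial_k(\Phi\xi)\,dx\Big|\lesssim(y+y^{\frac12}G)\|\xi\|_{W^{1,3}(\R^2)}.
\end{equation}
Moreover,
\begin{equation}\label{eq:p2}
\Big|\int_{\R^3}q\,v_3\,\partial_3\Phi\,dx\Big|\lesssim y^{\frac32}+yG.
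\end{equation}
\end{lemma}
\begin{proof}
Let $Z_1:=\cS_1$ and $Z_R:=\cS_R\setminus\cS_{R/2}$ for $R\ge2$. Choose cut-off functions $\chi_R(x_3)$ with $|\partial_3\chi_R|\lesssim R^{-1}$, equal to $1$ within distance $\frac R4$ of $Z_R$ and supported within distance $\frac R3$ of $Z_R$. On their supports $\langle x_3\rangle$ is comparable to $R$.

Let $1<r<\infty$. To estimate $\cR_{ij}\partial_k(\Phi\xi)$ on $Z_R$, split $\Phi=\chi_R\Phi+(1-\chi_R)\Phi$. For the first part we use the Calder\'on-Zygmund inequality. For the second, the kernel of $\partial_k\cR_{ij}$ is $O(|x|^{-4})$, so its $L^1(\R^2)$ norm at height $x_3$ is $O(|x_3|^{-2})$, and we use Young's inequality in $x'$. This gives
\begin{equation}\label{eq:R1}
\|\cR_{ij}\partial_k(\Phi\xi)\|_{L^r(Z_R)}\lesssim R^{-2+\frac1r}\big(\|\xi\|_r+\|\partial_k\xi\|_r\big).
\end{equation}
The last term is absent when $k=3$.

Now let $g:=w_3\partial_3\Phi$. We have $|\partial_3\Phi|\lesssim\langle x_3\rangle^{-3}$, and the kernel of $\cR_{ij}$ has $L^3(\R^2)$ norm $O(|x_3|^{-7/3})$ at height $x_3$. So Lemma \ref{lem:w} gives
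\begin{equation}\label{eq:R2}
\|\cR_{ij}(\chi_Rg)\|_{L^3(\R^3)}\lesssim R^{-\frac94}y^{\frac12},\qquad\|\cR_{ij}((1-\chi_R)g)\|_{L^\infty(Z_R)}\lesssim R^{-\frac73}.
\end{equation}

If $h$ is either $\partial_k(\Phi\xi)$ or $g$, then
\begin{equation}\label{eq:dual}
\int_{\R^3}qh\,dx=\int_{\R^3}\Sigma_{ij}\cR_{ij}h\,dx.
\end{equation}
Indeed, the Fourier transform shows that $\cR_{ij}(e^{-\delta x_3^2}\bar v_i\bar v_j)\to\bar p$ in $L^2(\R^2)$ as $\delta\to0$, boundedly for each $x_3$. Also $h\in L^1_{x_3}L^2_{x'}$, and $\bar v_i\bar v_j\cR_{ij}h$ is integrable by \eqref{eq:R1}--\eqref{eq:R2}. So \eqref{eq:dual} follows from the symmetry of $\cR_{ij}$ and dominated convergence.

Estimate \eqref{eq:p1} follows from \eqref{eq:dual}, \eqref{eq:R1} with $r=3$ and \eqref{eq:w3}, since $\sum_RR^{\frac32-\frac53}<\infty$. For \eqref{eq:p2} write $v_3\partial_3\Phi=\partial_3(\Phi\bar v_3)+g$. For the first term we use \eqref{eq:R1} with $r=3$ against $w\otimes w$, and with $r=6$ against the cross terms in $\Sigma$. Its contribution is at most a constant times
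\[
\sum_R\Big(R^{\frac32-\frac53}\,y\,\|\bar v\|_3+R^{\frac76-\frac{11}6}(yG)^{\frac12}\|\bar v\|_6\Big)\lesssim yG.
\]
By \eqref{eq:R2} and \eqref{eq:w3}, the contribution of $g$ is at most a constant times
\[
\sum_R\Big(R^{\frac32-\frac94}(y+y^{\frac12}G)y^{\frac12}+R^{\frac74-\frac73}(y^{\frac12}+G)\Big)\lesssim y^{\frac32}+yG.\qedhere
\]
\end{proof}

We can now state the energy inequality. What matters is that its right side is linear in $G$ and does not contain $y$.

\begin{proposition}[Energy inequality in the slab]\label{pro:energy}
For all $s\ge s_0$,
\begin{equation}\label{eq:energy}
\frac{dH}{ds}+\frac y2\le C(1+G).
\end{equation}
\end{proposition}
\begin{proof}
Assume that $L=1$ at the given instant and put $\psi:=\partial_t\Phi+\partial_3^2\Phi$. Then
\begin{equation}\label{eq:psi}
\int_\R\psi\,dx_3=0,\qquad|\psi|\lesssim y\,\Phi.
\end{equation}
The local energy identity reads
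\[
\frac{dH}{dt}+U^2=\frac12\int\psi|v|^2dx+\frac12\int v_3|v|^2\partial_3\Phi\,dx+\int v_3\,p\,\partial_3\Phi\,dx.
\]
Since $\psi$ and $\partial_3\Phi$ have mean zero, we may subtract $|\bar v|^2$, $\bar v_3|\bar v|^2$ and $\bar v_3\bar p$ in the three integrals respectively. By \eqref{eq:w3}, the first integral is at most a constant times
\[
y\sum_RR^{-2}\|\Sigma\|_{L^1(\cS_R)}\lesssim y^{\frac32}+yG.
\]
For the second, $\big|v_3|v|^2-\bar v_3|\bar v|^2\big|\lesssim|w|^3+|w||\bar v|^2$. By Lemma \ref{lem:w} it is at most a constant times
\[
\sum_RR^{-3}\big(R^{\frac94}y^{\frac32}+R^{\frac43}yG\big)\lesssim y^{\frac32}+yG.
\]
For the third, $v_3p-\bar v_3\bar p=w_3\bar p+v_3q$. We use \eqref{eq:w1} and $\|\bar p\|_3\lesssim\|\bar v\|_6^2\lesssim yG$ for the first term, and \eqref{eq:p2} for the second.

Altogether $\frac{dH}{dt}+U^2\lesssim y^{3/2}+yG$. By \eqref{eq:ds}, this gives $\frac{dH}{ds}+y-2\lesssim y^{1/2}+G$. Young's inequality finishes the proof.
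\end{proof}

The average $\bar v$ solves the 2D Euler equations, with $\bar v_3$ as a passive scalar, up to an error that is less than quadratic. To measure the error, let
\[
\|\xi\|_{(L)}:=L^{\frac13}\|\xi\|_3+L^{\frac43}\|\nabla'\xi\|_3+L\|\nabla'\xi\|_2.
\]

\begin{proposition}[Equation for the vertical average]\label{pro:average}
We have
\begin{equation}\label{eq:average}
\partial_t\bar v+\sum_{j\le2}\partial_j(\bar v_j\bar v)+(\nabla'\bar p,0)=f,
\end{equation}
where for every $\xi\in H^2(\R^2;\R^3)$
\begin{equation}\label{eq:f}
|\langle f,\xi\rangle|\lesssim L^{-2}(y+y^{\frac12}G)\|\xi\|_{(L)},\qquad\|\dv'\bar v'\|_{3/2}\lesssim L^{-\frac23}.
\end{equation}
Furthermore,
\begin{align}
\Big|\frac d{ds}\int_{\R^2}\bar v\cdot\xi\,dx'\Big|&\lesssim(1+G)\|\xi\|_{(L)},\label{eq:slow}\\
\|e^{\rho^2\Delta'}\partial_s\bar v\|_3&\lesssim(1+G)L^{\frac13}\rho^{-\frac23}\qquad\forall\rho\ge L.\label{eq:frozen}
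\end{align}
\end{proposition}
\begin{proof}
Assume that $L=1$. Testing \eqref{eq:NSE} with $\Phi\xi$ and using \eqref{eq:psi} gives \eqref{eq:average} with
\[
\langle f,\xi\rangle=\int_{\R^3}\big(\psi\,w\cdot\xi+\Sigma:\nabla(\Phi\xi)+q\dv(\Phi\xi)\big)dx-\int_{\R^2}\nabla'\bar v:\nabla'\xi\,dx'.
\]
The first term is $O(y\|\xi\|_3)$ by \eqref{eq:w1} and \eqref{eq:psi}. The second is bounded by \eqref{eq:w3}, because $\|\nabla(\Phi\xi)\|_{L^3(Z_R)}\lesssim R^{-5/3}\|\xi\|_{W^{1,3}}$. The third is bounded by \eqref{eq:p1}, and the last is at most $y\|\nabla'\xi\|_2$. Also $\dv'\bar v'=\int w_3\partial_3\Phi\,dx_3$, which is bounded in $L^{3/2}$ by \eqref{eq:w1}. This proves \eqref{eq:f}.

The two nonlinear terms in \eqref{eq:average} have $L^{6/5}$ norm at most $C\|\bar v\|_3\|\nabla'\bar v\|_2\le CGy$, and $\|\xi\|_6\lesssim\|\xi\|_{W^{1,3}}$. Dividing by $ds/dt=y$ gives \eqref{eq:slow}. Finally, if $\xi=e^{\rho^2\Delta'}\zeta$ with $\rho\ge1$, then $\|\xi\|_{(1)}\lesssim\rho^{-2/3}\|\zeta\|_{3/2}$. So \eqref{eq:frozen} follows by duality.
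\end{proof}

\section{Smallness of the vertical average}
In this section we show that $G$ is small compared with the present and recent values of $y$. The recent values are recorded by
\[
Y(s):=1+\int_{s_0}^se^{-\frac{s-\sigma}5}y(\sigma)\,d\sigma.
\]
For $0\le h\le s-s_0$ we have
\begin{equation}\label{eq:Y}
\int_{s-h}^sy\,d\sigma\le e^{\frac h5}Y(s),\qquad Y(s-h)\le e^{\frac h5}Y(s).
\end{equation}
The first step reduces the problem to the pointwise quantity
\[
\gamma:=L^2\|\nabla'e^{L^2\Delta'}\bar v\|_\infty.
\]

\begin{lemma}[Removal of the low frequencies]\label{lem:low}
There is a function $m(s)\ge0$ such that
\begin{equation}\label{eq:Gm}
G(s)\lesssim1+m(s)+\int_{s_0}^se^{-\frac{s-\sigma}4}m(\sigma)\,d\sigma.
\end{equation}
It satisfies $m\lesssim y$, and $m\le\eps y+C_\eps\gamma$ for every $\eps>0$. In particular,
\begin{equation}\label{eq:Gcrude}
G\lesssim y+Y.
\end{equation}
\end{lemma}
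\begin{proof}
Let $\rho=KL$, where $K\ge1$ is chosen below. Define
\[
G_0:=L^{\frac13}\|e^{\rho^2\Delta'}\bar v\|_3,\qquad m:=L^{\frac13}\big(\|\bar v-e^{\rho^2\Delta'}\bar v\|_3+\|\rho^2\Delta'e^{\rho^2\Delta'}\bar v\|_3\big).
\]
Then $G\le G_0+m$. Since $dL/ds=-L$, \eqref{eq:frozen} gives for almost every $s$
\[
\frac{dG_0}{ds}\le-\frac13G_0+CK^{-\frac23}(1+G_0+m)+2m.
\]
Fix $K$ with $CK^{-2/3}\le\frac1{12}$. Integrating and using $G_0(s_0)\lesssim1$ gives \eqref{eq:Gm}.

To bound $m$, assume that $L=1$. The gradient of the planar heat kernel at time $\tau$ has $L^{6/5}$ norm $C\tau^{-2/3}$, which is integrable near $\tau=0$. So both functions in the definition of $m$ have the form $k*\nabla'\bar v$ with a fixed kernel $k\in L^{6/5}(\R^2)$. Young's inequality gives $m\lesssim U\le y$.

Given $\eps$, choose $k_\eps$ whose Fourier transform lies in $C_c^\infty$ and with $\|k-k_\eps\|_{6/5}\le\eps$. Then $k_\eps$ is the convolution of a Schwartz function with the heat kernel at time $1$. Hence
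\[
\|k*\nabla'\bar v\|_3\le\eps U+\|k_\eps*\nabla'\bar v\|_2^{\frac23}\|k_\eps*\nabla'\bar v\|_\infty^{\frac13}\le\eps U+C_\eps U^{\frac23}\gamma^{\frac13}.
\]
Young's inequality for products gives the second bound for $m$.
\end{proof}

The next proposition is where the two-dimensional dynamics are used.

\begin{proposition}[Exclusion of two-dimensional collapse]\label{pro:euler}
For every $\eps>0$ there is a constant $C_\eps$ such that $\gamma\le\eps Y+C_\eps$ for all centres and all $s\ge s_0$.
\end{proposition}
\begin{proof}
Suppose that the claim fails for some $\eps$. Then there are centres and values $s_n$ such that
\[
Y_n:=\gamma(s_n)/\eps\ge Y(s_n),\qquad Y_n\to\infty.
\]
Here $L$, $\bar v$, $y$ and $Y$ are those of the $n$th centre.

\emph{Step 1: Rescaling.} By \eqref{eq:L0}, $\gamma$ is bounded for $t\le\frac{T^*}2$. So for large $n$ the time corresponding to $s_n$ exceeds $\frac{T^*}2$. Apply the Navier-Stokes scaling and a translation in time, so that $L=1$ and $t=0$ at $s=s_n$. Put
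\[
V_n(x',\tau):=Y_n^{-1}\bar v(x'+x_n',\tau/Y_n).
\]
By \eqref{eq:L0}, the time intervals on which the $V_n$ are defined exhaust $(-\infty,0]$. By the definition of $\gamma$, we can choose $x_n'$ and pass to a subsequence so that
\begin{equation}\label{eq:nontrivial}
\Big|\int_{\R^2}V_n(x',0)\cdot\xi_0\,dx'\Big|\ge\frac\eps5.
\end{equation}
Here $\xi_0$ is a fixed first derivative of the heat kernel at time $1$, multiplied by a coordinate vector.

\emph{Step 2: Bounds.} Write $s=s_n-h$, so that $L=e^h$ and $|d\tau|=Y_ne^{2h}y^{-1}dh$. For $h\ge1$, the Cauchy-Schwarz inequality and \eqref{eq:Y} give
\[
|\tau|\ge Y_ne^{2h-2}\Big(\int_{h-1}^hy\,dh'\Big)^{-1}\ge e^{h-2}.
\]
Fix $\tau_*\ge1$. On $(-\tau_*,0)$ we therefore have $1\le e^h\le e^2\tau_*$. Then \eqref{eq:ds} and \eqref{eq:Y} give
\begin{equation}\label{eq:enstrophy}
\int_{-\tau_*}^0\|\nabla'V_n\|_2^2\,d\tau\le Y_n^{-1}\int y\,dh\le2\tau_*^{\frac15}.
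\end{equation}
In the same way $\int(y/Y_n)^2d\tau=Y_n^{-1}\int L^2y\,dh\le C(\tau_*)$. By \eqref{eq:Gcrude} and \eqref{eq:Y},
\[
\|V_n\|_3\le G/Y_n\le C(\tau_*)(1+y/Y_n).
\]
So $V_n$ is bounded in $L^2(-\tau_*,0;L^3\cap\dot H^1)$. By \eqref{eq:slow}, $\partial_\tau V_n$ is bounded in $L^1(-\tau_*,0;H^{-2})$.

The field $V_n$ solves \eqref{eq:average}, with right side $f_n$ equal to the rescaling of $Y_n^{-2}f$. By \eqref{eq:f},
\begin{equation}\label{eq:fn}
\|f_n\|_{H^{-2}}\le C(\tau_*)Y_n^{-\frac12}(1+y/Y_n)^{\frac32}\longrightarrow0\quad\text{in }L^1(-\tau_*,0).
\end{equation}
Also $\|\dv'V_n'\|_{3/2}\lesssim Y_n^{-1}$. By the Aubin-Lions-Simon lemma \cite{Si}, a subsequence of $V_n$ converges in $L^2(-\tau_*,0;L^2_{loc})$ for every $\tau_*$. The limit $V$ lies in $L^2(-\tau_*,0;L^3\cap\dot H^1)$ and satisfies \eqref{eq:enstrophy}. With $\Omega:=\partial_1V_2-\partial_2V_1$, it solves
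\[
\dv'V'=0,\qquad\partial_\tau\Omega+\dv'(V'\Omega)=0,\qquad\partial_\tau V_3+\dv'(V'V_3)=0
\]
on $\R^2\times(-\infty,0)$.

\emph{Step 3: The limit is zero.} We recall the commutator lemma \cite[Lemma II.1]{DL}. If $b\in H^1_{loc}$, $\Omega\in L^2_{loc}$ and $\eta_\delta$ is a mollifier, then $\eta_\delta*(b\cdot\nabla'\Omega)-b\cdot\nabla'(\eta_\delta*\Omega)\to0$ in $L^1_{loc}$. Its local $L^1$ norm is bounded by a constant times the product of the local $L^2$ norms of $\nabla'b$ and $\Omega$.

For $b=V'$ this product is integrable in $\tau$. So $\beta:=\Omega^2/(1+\Omega^2)$ solves $\partial_\tau\beta+\dv'(V'\beta)=0$. Test this equation with a cut-off at radius $R$. As $\beta\le|\Omega|$, the error is $O(R^{-2/3}\|V\|_3\|\Omega\|_2)$, which tends to zero in $L^1(-\tau_*,0)$. Hence $\int\beta\,dx'$ does not depend on $\tau$.

Since $\beta\le\Omega^2$, \eqref{eq:enstrophy} shows that this constant is $O(\tau_*^{-4/5})$ for every $\tau_*$. Thus $\Omega=0$. So $V'$ is harmonic and in $L^3$, and hence $V'=0$. Then $V_3$ does not depend on $\tau$, and \eqref{eq:enstrophy} gives $V_3=0$ as well.

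\emph{Step 4: The final time.} By \eqref{eq:average} there is a fixed matrix field $\zeta\in L^3(\R^2)$ such that
\[
\frac d{d\tau}\int V_n\cdot\xi_0\,dx'=\int(V_n\otimes V_n):\zeta\,dx'+\langle f_n,\xi_0\rangle.
\]
The sequence $V_n\otimes V_n$ is bounded in $L^1(-1,0;L^{3/2})$ and tends to zero in $L^1(-1,0;L^1_{loc})$. Together with \eqref{eq:fn}, this shows that the right side tends to zero in $L^1(-1,0)$. So does $\int V_n\cdot\xi_0\,dx'$ itself. Therefore $\int V_n\cdot\xi_0\,dx'\to0$ uniformly on $[-1,0]$, which contradicts \eqref{eq:nontrivial}.
\end{proof}

Lemma \ref{lem:low} and Proposition \ref{pro:euler} give $m\le\eps(y+Y)+C_\eps$ for every $\eps>0$. By \eqref{eq:Y}, $\int_{s_0}^se^{-(s-\sigma)/4}Y(\sigma)\,d\sigma\le20Y(s)$. So \eqref{eq:Gm} yields
\begin{equation}\label{eq:Gsmall}
G\le\eps(y+Y)+C_\eps\qquad\forall\eps>0.
\end{equation}

\section{Inductive bounds and proof of Theorem \ref{thm:typeI}}\label{sec:induction}
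Inequalities \eqref{eq:energy} and \eqref{eq:Gsmall} already bound the mean of $y$ over long intervals that start at $s_0$. They cannot be restarted directly at a later scale, because $H$ contains the energy of all low horizontal frequencies. We remove that energy by subtracting a fixed smooth field, in the spirit of Calder\'on \cite{Ca}.

\begin{proposition}[Inductive step]\label{pro:inductive}
There is a constant $C_1$ with the following property. If $N\ge1$ and $y(s_1)+Y(s_1)\le N$, then
\begin{equation}\label{eq:inductive}
\int_{s_1}^{s_1+h}(y+Y)\,ds\le C_1h+C_2(N)\qquad\forall h\ge0.
\end{equation}
The constant $C_1$ does not depend on $N$, and $C_2(N)$ does not depend on $s_1$.
\end{proposition}
\begin{proof}
Let $L_1=e^{-s_1}$ and define
\[
W:=e^{L_1^2\Delta'}\bar v(s_1),\qquad H_W:=\frac12\int_{\R^3}\Phi|v-W|^2dx=H-\int_{\R^2}\bar v\cdot W\,dx'+\frac12\|W\|_2^2.
\]
By \eqref{eq:Gcrude} we have $G(s_1)\lesssim N$. Hence $\|W\|_{(L)}\lesssim Ne^{-(s-s_1)/3}$ for $s\ge s_1$.

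At $s=s_1$, scale so that $L_1=1$. Then Lemma \ref{lem:w} gives
\[
2H_W(s_1)=\|\bar v-W\|_2^2+\int\Phi|w|^2dx\lesssim U^2+\sum_RR^{-2+\frac74}y^{\frac12}\lesssim N^2.
\]
By \eqref{eq:energy} and \eqref{eq:slow},
\[
\frac{dH_W}{ds}+\frac y2\le C(1+G)+CNe^{-\frac{s-s_1}3}(1+G).
\]
We apply \eqref{eq:Gsmall} to the first term on the right with a small fixed $\eps$, and to the second with $\eps/N$. This gives
\[
\frac{dH_W}{ds}+\frac y2\le\frac{y+Y}{24}+C+C(N)e^{-\frac{s-s_1}3}.
\]
The definition of $Y$ implies that
\[
\int_{s_1}^{s_1+h}Y\,ds\le h+5N+5\int_{s_1}^{s_1+h}y\,ds.
\]
Integrating the previous inequality and using $H_W\ge0$, we obtain $\frac14\int_{s_1}^{s_1+h}y\,ds\le Ch+C(N)$. The last two bounds give \eqref{eq:inductive}.
\end{proof}

To pass from a Besov bound to the scaled energy, we use a theorem of Seregin and Zhou. The bound for the pressure term is contained in their proof.

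\begin{proposition}[{\cite[Theorem 1.2]{SZ}}]\label{pro:SZ}
Let $(v,p)$ be a suitable weak solution on $\R^3\times(0,T)$, with $v\in L^3$ and $p\in L^{3/2}$ there. Suppose that $v\in L^\infty(0,T;\dot B^{-1}_{\infty,\infty}(\R^3))$. Then for every $\delta>0$ there exist $M$ and $r_0>0$ such that $\mathbf I(z,r)\le M$ for all $z\in\R^3\times[\delta,T]$ and $r\le r_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:typeI}]
Fix $N\ge2C_1$ so large that $y(s_0)+Y(s_0)\le N$ for every centre. Put $h_0:=2+C_2(N)/C_1$. If $y(s_1)+Y(s_1)\le N$, then by \eqref{eq:inductive} the mean of $y+Y$ over $[s_1+1,s_1+h_0]$ is at most $2C_1\le N$. So the hypothesis of Proposition \ref{pro:inductive} holds again, with the same $N$, at some point of that interval. Iterating from $s_0$ and using \eqref{eq:Gcrude}, we obtain
\begin{equation}\label{eq:uniform}
\sup_{s\ge s_0}\int_s^{s+1}(y+Y+G)\,d\sigma\lesssim1.
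\end{equation}

Let $0<\rho\le(T^*)^{1/2}$ and $s_\rho:=-\log\rho$. By \eqref{eq:L0} we have $s_\rho\ge s_0$. Choose $s_1\in[s_\rho,s_\rho+1]$ with $G(s_1)\lesssim1$. For $s\ge s_1$, \eqref{eq:frozen} and \eqref{eq:uniform} give
\[
\rho^{\frac13}\|e^{\rho^2\Delta'}\bar v(s)\|_3\lesssim G(s_1)+\int_{s_\rho}^\infty e^{-\frac{\sigma-s_\rho}3}(1+G)\,d\sigma\lesssim1.
\]
As $s\to\infty$, $\bar v(s)\to v(\cdot,a,t_0)$ in $L^3(\R^2)$. The constants do not depend on the centre, so for $t_0\in[\frac{T^*}2,T^*)$
\[
\|e^{2\rho^2\Delta}v(\cdot,t_0)\|_{L^\infty(\R^3)}\lesssim\rho^{-\frac23}\sup_{a\in\R}\|e^{\rho^2\Delta'}v(\cdot,a,t_0)\|_3\lesssim\rho^{-1}.
\]
For $\rho>(T^*)^{1/2}$ the same bound follows from $v\in L^\infty_tL^2_x$. Since $v$ is bounded on compact subintervals of $(0,T^*)$, we conclude that $v\in L^\infty(\delta,T^*;\dot B^{-1}_{\infty,\infty})$ for every $\delta>0$. Proposition \ref{pro:SZ} now gives \eqref{eq:typeI}.
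\end{proof}

\section{A region of regularity and backward uniqueness}
Theorem \ref{thm:typeI} allows us to zoom in on a singular point. The limits belong to the following class.

\begin{definition}\label{def:A}
Let $\cA(M,A)$ be the set of pairs $(V,P)$ on $\R^3\times(-\infty,0]$ such that
\begin{itemize}
\item $(V,P)$ is a suitable weak solution in every $Q(R)$, and $V$ is weakly continuous in time with values in $L^2_{loc}$,
\item $\mathbf I(z,r)\le M$ for all $z\in\R^3\times(-\infty,0]$ and $r>0$,
\item $\|\partial_3V(\cdot,t)\|_X\le A$ for all $t\le0$.
\end{itemize}
\end{definition}

This class is invariant under scaling, translations in space and backward translations in time.

\begin{lemma}[Compactness and persistence of singularities]\label{lem:compact}
Let $(V_k,P_k)$ satisfy the conditions of Definition \ref{def:A} for times in $[-T_k,0]$ and radii $r\le R_k$, where $T_k,R_k\to\infty$. Then a subsequence converges to some $(V,P)\in\cA(M,A)$. The velocities converge in $L^3(Q(R))$ for every $R$, and weakly in $L^2_{loc}$ at every time $t\le0$. If $\|V_k\|_{L^\infty(Q(r))}\to\infty$ for every $r>0$, then the origin is a singular point of $V$.
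\end{lemma}
\begin{proof}
The convergence in $L^3$, the suitability of the limit and the last assertion are \cite[Lemma 2.2 and Proposition 2.3]{AB}, which go back to \cite{Lin,RS}. Convergence at every time follows from the equation and the Arzel\`a-Ascoli theorem. The bound on $\mathbf I$ passes to the limit by lower semicontinuity.

So does the bound in $X$. Indeed, bounded sets of $X$ are bounded in $L^{5/4}_{loc}$. Moreover, the integral in \eqref{eq:X} is the supremum of $\int fg\,dx$ over bounded, compactly supported $g$ that vanish for $x_3\notin E$ and satisfy $\|g(\cdot,x_3)\|_3\le1$.
\end{proof}

We now use the approximate translation invariance at large distances.

\begin{proposition}[Exterior region of regularity]\label{pro:exterior}
If $(V,P)\in\cA(M,A)$, then there is $R$ such that $V$ is bounded on $\{|x|>R\}\times(-4,0)$.
\end{proposition}
\begin{proof}
We first note that every $f\in X$ satisfies
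\begin{equation}\label{eq:decay}
\int_{B(x,\varrho)}|f|\longrightarrow0\qquad\text{as }|x|\to\infty,\text{ for each fixed }\varrho.
\end{equation}
If $x_3$ stays bounded, this follows from dominated convergence. For $|x_3|\to\infty$, let $E_\delta:=\{b:\|f(\cdot,b)\|_{3/2}>\delta\}$, which has finite measure by \eqref{eq:X}. The integral in \eqref{eq:decay} is at most
\[
C(\varrho)\big(\delta+\|f\|_X|E_\delta\cap(x_3-\varrho,x_3+\varrho)|^{\frac13}\big),
\]
and the second term tends to zero.

Suppose that the proposition fails. Then there are points $z_k=(x_k,t_k)$ with $|x_k|\to\infty$, $t_k\in[-4,0]$ and $\|V\|_{L^\infty(Q(z_k,1/k))}\ge k$. By Lemma \ref{lem:compact}, a subsequence of the translates $V(\cdot+x_k,\cdot+t_k)$ converges to a solution $\tilde V$ that is singular at the origin. By \eqref{eq:decay} and dominated convergence in time, $\partial_3\tilde V=0$. Hence
\[
\frac1r\int_{Q(r)}|\nabla\tilde V|^2\le2\int_{-r^2}^0\int_{|x'|<r}|\nabla\tilde V|^2dx'dt\longrightarrow0\qquad\text{as }r\to0.
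\]
By the criterion of Caffarelli, Kohn and Nirenberg \cite{CKN} (see \cite[Chapter 6]{Se} for backward cylinders), the origin is then not singular. This is a contradiction.
\end{proof}

In this region we can apply the following consequences of the Carleman inequalities of Escauriaza, Seregin and \v{S}ver\'ak.

\begin{proposition}[{\cite[Theorems 5.1 and 4.1]{ESS}}]\label{pro:ESS}
Let $\omega$, $\nabla\omega$, $\nabla^2\omega$ and $\partial_t\omega$ be bounded on $\mathcal O\times(t_1,t_2)$, and suppose that $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$ there. Then $\omega\equiv0$ in each of the following cases.
\begin{itemize}
\item[(i)] $\mathcal O$ is a half-space and $\omega(\cdot,t_2)=0$.
\item[(ii)] $\mathcal O=\R^3$ and $\omega$ vanishes on $B\times(t_1,t_2)$ for some ball $B$.
\end{itemize}
\end{proposition}

\begin{proposition}[The profile depends on $x_3$]\label{pro:profile}
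If $(V,P)\in\cA(M,A)$ is singular at the origin, then $\partial_3V(\cdot,0)\not\equiv0$.
\end{proposition}
\begin{proof}
Suppose that $V(x,0)=F(x')$. Then $F\in L^2_{loc}(\R^2)$, and for every $\varrho$
\[
\int_{B(0,\varrho)}|\lambda V(\lambda x,0)|^2dx\le2\varrho\int_{|x'|<\lambda\varrho}|F|^2dx'\longrightarrow0\qquad\text{as }\lambda\to0.
\]
Apply Lemma \ref{lem:compact} to $\lambda V(\lambda x,\lambda^2t)$ with $\lambda\to0$. The limit belongs to $\cA(M,A)$, is singular at the origin and vanishes at $t=0$. We call it $V$ again and put $\omega=\nabla\times V$.

Let $R$ be as in Proposition \ref{pro:exterior}. The pressure is bounded in $L^{3/2}$ on unit cylinders. So by local regularity theory \cite[Chapter 6]{Se}, all spatial derivatives of $V$ are bounded and continuous on $\{|x|\ge R+1\}\times[-2,0]$. The vorticity equation then shows that Proposition \ref{pro:ESS}(i) applies. Thus $\omega=0$ on $\{x_1>R+1\}\times(-2,0)$.

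By \cite{CKN}, the points with $t<0$ near which $V$ is unbounded form a relatively closed set of one-dimensional parabolic measure zero. For $t>-4$ they lie in $\{|x|\le R\}$. So almost every $t\in(-1,0)$ has a neighbourhood $J$ such that $V$ is bounded on $\R^3\times J$. After shrinking $J$, the spatial derivatives of $V$ are bounded there as well, and Proposition \ref{pro:ESS}(ii) gives $\omega(\cdot,t)=0$.

For such $t$ the field $V(\cdot,t)$ is harmonic. It satisfies $\int_{B(0,r)}|V|^2\le Mr$ for all $r$, so it is zero. Hence $V=0$ on $\R^3\times(-1,0)$, which contradicts the singularity at the origin.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:profile}}
\subsection{Proof of Theorem \ref{thm:profile}}
Let $A$ be a bound for $\|\partial_3v(\cdot,t)\|_X$ on $(0,T^*)$. By lower semicontinuity it is also a bound at $t=T^*$. Since \eqref{eq:H} holds, Theorem \ref{thm:typeI} gives \eqref{eq:typeI}.

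Suppose that \eqref{eq:profile} fails for every choice of $\eps$, $r_1$ and $\Lambda$. Then for each $k\ge2$ there is $r_k<1/k$ with
\[
\int_{r_k<|x-x_0|<kr_k}|\partial_3v(x,T^*)|\,dx\le\frac{r_k}k.
\]
Put $\lambda_k:=k^{1/2}r_k\to0$ and $V_k(x,t):=\lambda_kv(x_0+\lambda_kx,T^*+\lambda_k^2t)$. Then
\[
\int_{k^{-1/2}<|x|<k^{1/2}}|\partial_3V_k(x,0)|\,dx\le k^{-\frac32}.
\]
By Lemma \ref{lem:compact}, a subsequence converges to an element $V$ of $\cA(M,A)$ that is singular at the origin. The locally integrable function $\partial_3V(\cdot,0)$ vanishes away from $x=0$, and hence almost everywhere. This contradicts Proposition \ref{pro:profile}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
After a rotation, $e=e_3$. We have $-\Delta\partial_3v=\nabla\times\partial_3\omega$ and $\partial_3\omega_3=-\partial_1\omega_1-\partial_2\omega_2$. So the Calder\'on-Zygmund inequality gives
\[
\|\partial_3v\|_{L^{3/2}(\R^3)}\lesssim\|(\omega_1,\omega_2)\|_{L^{3/2}(\R^3)}.
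\]
It is therefore enough to treat $\partial_3v$.

Suppose that $\|\partial_3v(\cdot,t)\|_{L^{3/2}}\le A$ for $t$ near $T^*$. After moving the origin of time, this holds on $(0,T^*)$. By weak convergence it also holds at $t=T^*$.

Since $v\in L^3$ and $p\in L^{3/2}$ on $\R^3\times(0,T^*)$, the $\eps$-regularity criterion \cite{CKN,Lin} shows that $v$ is bounded for large $|x|$ and $t\ge\frac{T^*}2$. A bounded strong solution can be continued, so $v$ has a singular point $(x_0,T^*)$. Theorem \ref{thm:profile} and H\"older's inequality now give $c>0$ such that
\[
\int_{r<|x-x_0|<\Lambda r}|\partial_3v(x,T^*)|^{\frac32}dx\ge c\qquad\forall r\in(0,r_1).
\]
The annuli with $r=\Lambda^{-j}r_1$, $j=1,2,\dots$, are disjoint. Summing over $j$ contradicts $\partial_3v(\cdot,T^*)\in L^{3/2}(\R^3)$. This proves \eqref{eq:main}.

Finally, let $v$ be a weak Leray-Hopf solution as in the last assertion. For almost every $t_1\in(0,T)$ we have $v(\cdot,t_1)\in H^1$, and the energy inequality holds starting from $t_1$. By weak-strong uniqueness \cite{Le}, $v$ agrees with the strong solution issued from $v(\cdot,t_1)$ for as long as that solution exists. The assumed bound holds for it at almost every time before $T$, and so at every such time by lower semicontinuity. By \eqref{eq:main}, its first blow-up time cannot lie in $(t_1,T]$. As $t_1$ can be taken arbitrarily small, $v$ is smooth on $\R^3\times(0,T]$.\qed

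\end{document}
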